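\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\Av}{\mathop{\rm Av}\nolimits_T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\title{On the exclusion process in the class of translation invariant initial distributions: convergence to equilibrium and decay property}
\author{Claude}
\date{Autonomous unpublished manuscript}

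\begin{document}
\maketitle

\begin{abstract}
We consider the exclusion process on $\Z^d$ with an arbitrary translation invariant jump law, without assumptions of symmetry, finite range or finite moments. We prove that every ergodic initial distribution converges, as $t\to+\infty$, to the Bernoulli measure of the same density, provided that the jumps generate $\Z^d$. This condition is also necessary. The proof rests on a mean $L^1$-contraction property and on estimates obtained in the periodic case.
\end{abstract}

\section{Introduction}\label{sec1}

Let $p$ be a probability measure on $\Z^d$, $d\ge1$, with $p(0)=0$. On the space of configurations $X=\{0,1\}^{\Z^d}$ we consider the Markov process with generator
\begin{equation}\label{gen}
Lg(\eta)=\sum_{x,z\in\Z^d}p(z)\,\eta(x)(1-\eta(x+z))\,[g(\sigma_{x,x+z}\eta)-g(\eta)],
\end{equation}
where $\sigma_{x,y}$ exchanges the values at $x$ and $y$. We use its graphical construction.

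\begin{definition}\label{def1}
Attach to the ordered pairs $(x,x+z)$ independent Poisson clocks of rates $p(z)$. When the clock $(x,y)$ rings, replace $(\eta(x),\eta(y))$ by $(\eta(x)\wedge\eta(y),\eta(x)\vee\eta(y))$. The resulting process $\eta_t$ is the \emph{exclusion process}. Several exclusion processes are \emph{coupled} if they use the same clocks, and these are independent of the initial configurations. A site where two coupled processes differ is a \emph{discrepancy}.
\end{definition}

The clocks involving a given site have total rate $2$. Tracing them backward in time, one sees that $\eta_t(x)$ is almost surely determined by finitely many rings and initial values. The coupling preserves the pointwise order of configurations. The Bernoulli product measures $\nu_\alpha$, $0\le\alpha\le1$, are stationary; see \cite[Chapter VIII]{Li85}.

Our starting point is the following property of the coupling, which goes back to T.M.~Liggett \cite{Li76}. We include a proof, since we make no irreducibility assumption in it.

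\begin{proposition}[mean $L^1$-contraction]\label{pro1}
Let $\eta_t,\xi_t$ be coupled, and let the law of $(\eta_0,\xi_0)$ be translation invariant. Then $\E\eta_t(0)$ is constant and
$$
D(t)=\E|\eta_t(0)-\xi_t(0)|
$$
is non-increasing. Moreover, if $z=0$ or $z$ is a finite sum of points of the support of $p$, then
\begin{equation}\label{opp}
\lim_{t\to+\infty}\P\big(\eta_t(0)>\xi_t(0),\ \eta_t(z)<\xi_t(z)\big)=0.
\end{equation}
\end{proposition}

\begin{proof}
A ring of the clock $(x,y)$ preserves the number of particles of each process in $\{x,y\}$. It also preserves the number of discrepancies there, unless $x$ and $y$ carry discrepancies of opposite signs. In that case both disappear, and we speak of an annihilation. By translation invariance, the expected change at $0$ caused by the clock $(-y,0)$ equals the expected change at $y$ caused by the clock $(0,y)$. Hence $\E\eta_t(0)$ is constant, and $D(t)-D(t')$ is twice the expected number of annihilations caused by the clocks $(0,y)$, $y\in\Z^d$, during $(t,t']$.

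For $z=0$ relation (\ref{opp}) is trivial. Otherwise choose distinct sites $0=x_0,x_1,\ldots,x_k=z$ with $p(x_{i+1}-x_i)>0$. Consider the event that during $(t,t+1]$ the clocks $(x_0,x_1),\ldots,(x_{k-1},x_k)$ ring in this order, $k$ times over, and no other ring involves these sites. It is independent of the past and has a probability $c>0$ not depending on $t$.

On this event both configurations get sorted along the path, so they become comparable there. If the path initially carried discrepancies of both signs, an annihilation must have occurred on it. Thus the probability in (\ref{opp}) is at most $k(D(t)-D(t+1))/(2c)$, which tends to zero.
\end{proof}

Let $\mu$ be a translation invariant law on $X$, and let $\mu_t$ be the law of $\eta_t$ when $\eta_0$ has law $\mu$. Put $C_R=\{x\in\Z^d:\ |x|_\infty\le R\}$. By the ergodic theorem the density
$$
\rho(\eta)=\lim_{R\to\infty}|C_R|^{-1}\sum_{x\in C_R}\eta(x)
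$$
exists $\mu$-almost surely, and it is constant if $\mu$ is ergodic under translations. It is a classical question whether an ergodic $\mu$ of density $\alpha$ satisfies $\mu_t\to\nu_\alpha$. We answer it under the sole assumption
\begin{equation}\label{ND}
\mbox{the set } \{z:\ p(z)>0\} \mbox{ generates the group } \Z^d.
\end{equation}

\begin{theorem}\label{th1}
Under condition (\ref{ND}), for every translation invariant $\mu$,
$$
\mu_t\to\int_X\nu_{\rho(\eta)}\,\mu(d\eta)\quad\mbox{weakly as } t\to+\infty.
$$
In particular, $\mu_t\to\nu_\alpha$ if and only if $\rho=\alpha$ holds $\mu$-almost surely.
\end{theorem}

We deduce this from a stronger statement, which gives convergence in Ornstein's $\bar d$-distance.

\begin{theorem}\label{th2}
Assume (\ref{ND}). Let $\eta_t,\xi_t$ be coupled, where $\eta_0$ has an ergodic law of density $\alpha$, and $\xi_0$ is independent of $\eta_0$ and has law $\nu_\alpha$. Then
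\begin{equation}\label{dec}
\lim_{t\to+\infty}\E|\eta_t(0)-\xi_t(0)|=0.
\end{equation}
Conversely, if (\ref{ND}) fails, then some ergodic law which is not a Bernoulli measure is stationary.
\end{theorem}

For symmetric $p$, Theorem~\ref{th1} follows from duality, see \cite[Chapter VIII]{Li85}. In the asymmetric case the coupling method shows that the limit points of $\mu_t$ are mixtures of Bernoulli measures. The difficulty is to exclude that an ergodic law separates into ever larger regions of different densities. E.D.~Andjel \cite{An} excluded this for nearest neighbour jumps on $\Z$, and T.S.~Mountford \cite{Mo} for jumps on $\Z$ with finite range and non-zero mean. For the latter class, C.~Bahadoran and T.S.~Mountford \cite{BM} also treated initial configurations without translation invariance. In several dimensions the hydrodynamic limit \cite{Re} and the conservation of local equilibrium \cite{La} are known for product initial measures. To the best of our knowledge, the question for ergodic $\mu$ has remained open for jumps with a drift in every dimension $d\ge2$, even nearest neighbour ones, and for general jumps of infinite range on $\Z$.

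Theorem~\ref{th2} also applies to individual configurations. For a bounded function $v$ on $\Z^d$ write
$$
N_1(v)=\limsup_{R\to\infty}|C_R|^{-1}\sum_{x\in C_R}|v(x)|,\qquad v^{(l)}(x)=|C_l|^{-1}\sum_{y\in C_l}v(x+y).
$$

\begin{corollary}\label{cor1}
Assume (\ref{ND}). Let $\eta_0$ be a deterministic configuration such that $N_1(\eta_0^{(l)}-\alpha)\to0$ as $l\to\infty$. Couple $\eta_t$ with a process $\xi_t$ started from $\nu_\alpha$. Then
$$
\lim_{t\to+\infty}N_1\big(\E|\eta_t-\xi_t|\big)=0.
$$
This holds for every Besicovitch almost periodic $\eta_0$ with mean value $\alpha$. If $\eta_0$ is periodic, the law of $\eta_t$ converges weakly to $\nu_\alpha$.
\end{corollary}

Our use of the mean $L^1$-contraction parallels that of E.Yu.~Panov \cite{Pa}, who studied Besicovitch almost periodic entropy solutions of $u_t+{\rm div}\,\varphi(u)=0$. He showed that such a solution tends to its mean value if, for each non-zero $k$ in the group generated by its spectrum, $k\cdot\varphi$ is affine on no interval. His method uses the mean $L^1$-contraction to replace a solution by simpler ones, uniformly in time. These are studied on a torus, and the ergodic theorem identifies the mean values. His non-degeneracy condition, however, fails for the conservation law associated with (\ref{gen}) when $d\ge2$.

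\begin{example}
Let $d=2$ and $p(1,0)=p(0,1)=1/2$. The hydrodynamic equation is $u_t+\frac12(\partial_1+\partial_2)(u(1-u))=0$. Every function of $x_1-x_2$ with values in $[0,1]$ is a stationary entropy solution, so stripes parallel to the drift do not decay. By Corollary~\ref{cor1}, periodic and almost periodic striped configurations of particles do decay. The proof must therefore use the nonlinearity along the drift and the noise across it.
\end{example}

\begin{remark}\label{rem1}
Suppose that the two kinds of discrepancies survive with positive density. By contraction, $\eta_t\vee\xi_t$ and $\eta_t\wedge\xi_t$ are then close, at all late times, to true exclusion processes. Each of these obeys an approximate conservation law (Section~\ref{sec2}). It follows that the two kinds travel at different speeds, which forces a bounded interaction functional to exceed its bound (Section~\ref{sec3}).

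The use of entropy production and of one-block and two-block estimates is due to Guo, Papanicolaou and Varadhan \cite{GPV}. The Feynman--Kac bound for currents is standard in the theory of non-gradient systems \cite{KL}. Interaction functionals of this kind were used in one dimension by Bony \cite{Bo} and Varadhan; see \cite{GP} for conservation laws. Here the kernel of the functional is the resolvent of the reversed jump walk. This choice handles all frequencies at once and requires no moments of $p$.
\end{remark}

\section{Estimates for one process. Reduction to the periodic case}\label{sec2}

In this section $\zeta_t$ is an exclusion process with a translation invariant initial law, $\mu_t$ is its law at time $t$, and (\ref{ND}) holds. We fix $e$ with $p(e)>0$. Constants $C$ depend only on $p$.

The initial configurations and the clocks form a probability space on which $\Z^d$ acts by measure preserving maps. All random fields $v(x)$, $x\in\Z^d$, considered below commute with this action, and we identify $v$ with $v(0)\in L^2$. Put
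$$
\la u,v\ra=\E\,u(0)v(0),\quad \|v\|^2=\la v,v\ra,\quad \tau_zv(x)=v(x+z),\quad \nabla_z=\tau_z-1.
$$
The operators $\tau_z$ are unitary and commute. Define
$$
S=\frac12\sum_zp(z)(\tau_z+\tau_{-z}-2),\qquad A=\frac12\sum_zp(z)(\tau_z-\tau_{-z}).
$$
The operator $S$ is symmetric, $A$ is antisymmetric, and
\begin{equation}\label{form}
\sum_zp(z)\la\nabla_zu,\nabla_zv\ra=-2\la u,Sv\ra.
\end{equation}
Their symbols on $\T^d=(\R/2\pi\Z)^d$ are $-\psi$ and $im$, where
$$
\psi(\theta)=\sum_zp(z)(1-\cos\theta\cdot z),\qquad m(\theta)=\sum_zp(z)\sin\theta\cdot z.
$$
By the Cauchy--Schwarz inequality $m^2\le2\psi$. Condition (\ref{ND}) says exactly that $\psi(\theta)>0$ for $\theta\ne0$.

The operators $S+A$, $S-A$ and $S$ generate the random walk with jump law $p$, the reversed walk and the symmetrized walk. In particular $P_r=e^{rS}$ is the convolution with an even probability kernel $\pi_r$. By the spectral theorem,
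\begin{equation}\label{op}
\|SP_r\|\le r^{-1},\qquad \|AP_r\|\le r^{-1/2},\qquad \sum_zp(z)\|\nabla_zP_rv\|^2\le r^{-1}\|v\|^2.
\end{equation}
Let $d\theta$ be the Haar probability measure on $\T^d$. Since $\psi(\theta)\ge p(e)(1-\cos\theta\cdot e)$,
\begin{equation}\label{int}
\sum_x\pi_r(x)^2\le\int e^{-r\psi}d\theta\le Cr^{-1/2},\qquad \int\psi e^{-2r\psi}d\theta\le Cr^{-3/2}.
\end{equation}
Finally, set
$$
f(u)=u(1-u),\qquad F_t(x)=\tfrac12\big(\zeta_t(x)-\zeta_t(x+e)\big)^2.
$$
The mean of $F$ under $\nu_\alpha$ is $f(\alpha)$.

We approximate $\zeta$ by processes on the tori $\Lambda=(\Z/N\Z)^d$. Restrict $\zeta_0$ to a cube of side $N$, extend it periodically, and shift it by a uniformly distributed element of $\Lambda$. With probability $1/N$ replace the result by a uniformly distributed configuration, so that every configuration on $\Lambda$ has positive probability. Then run the dynamics (\ref{gen}) with $x\in\Lambda$, $z\in\Z^d$. The law $\mu_t^N$ of this process is translation invariant. The backward exploration from finitely many sites over a bounded time is finite, so the finite-dimensional distributions of the periodic process converge to those of $\zeta$ as $N\to\infty$.

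For functions on $\{0,1\}^\Lambda$, let $|g|_2$ be the $\ell^2$ norm for the counting measure. This measure is stationary, because the rates into and out of each site are equal. Hence
\begin{equation}\label{dir}
\EE(g):=-\sum_\zeta g(\zeta)Lg(\zeta)=\frac14\sum_{x\in\Lambda}\sum_zp(z)\,|g\circ\sigma_{x,x+z}-g|_2^2.
\end{equation}

For a law $\mu$ on $X$, let $\kappa_z(\mu)\le\sqrt2$ be the least constant such that
\begin{equation}\label{kappa}
|\E_\mu(g-g\circ\sigma_{0,z})|\le\kappa_z(\mu)\big(\E_\mu g^2+\E_\mu(g\circ\sigma_{0,z})^2\big)^{1/2}
\end{equation}
for all local functions $g$, and hence for all continuous ones. Put
$$
\delta(\mu)^2=\sum_zp(z)\kappa_z(\mu)^2.
$$
Both $\kappa_z$ and $\delta$ are lower semicontinuous under weak convergence.

\begin{lemma}\label{lem1}
We have $\displaystyle\int_0^\infty\delta(\mu_t)^2dt\le3$.
\end{lemma}

\begin{proof}
Let $g_t=\sqrt{\mu_t^N}$ and $H(t)=\sum_\zeta\mu_t^N(\zeta)\log\mu_t^N(\zeta)\in[-|\Lambda|\log2,0]$. The inequality $\log y\le2(\sqrt y-1)$ and translation invariance give
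$$
H'(t)=\sum_\zeta\mu_t^N\,L\log\mu_t^N\le-2\EE(g_t)=-\frac{|\Lambda|}2\sum_zp(z)|g_t\circ\sigma_{0,z}-g_t|_2^2.
$$
By the Cauchy--Schwarz inequality, (\ref{kappa}) holds on the torus with the constant $\sqrt2\,|g_t\circ\sigma_{0,z}-g_t|_2$. Passing to the limit for local test functions, we get
$$
\kappa_z(\mu_t)^2\le2\liminf_{N\to\infty}|g_t\circ\sigma_{0,z}-g_t|_2^2.
$$
Fatou's lemma now bounds the integral by $4\log2<3$.
\end{proof}

From now on $K\ge1$ is a real parameter, $n\ge1$ is an integer, and
\begin{equation}\label{par}
T=n^2,\qquad r=KT,\qquad t_j=jn\quad(0\le j\le n).
\end{equation}
The next lemma is an approximate conservation law for the smoothed density.

\begin{lemma}\label{lem2}
The field $u_t=P_r\zeta_t$ satisfies
\begin{equation}\label{slow}
\|u_t-u_{t'}\|\le CK^{-1/2}\quad\mbox{for } |t-t'|\le n,
\end{equation}
and
\begin{equation}\label{law}
u_{t_{j+1}}-u_{t_j}=-\int_{t_j}^{t_{j+1}}AP_rF_t\,dt+Y_j,\qquad \sum_{j=0}^{n-1}\|Y_j\|\le CK^{-1/2}.
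\end{equation}
\end{lemma}

\begin{proof}
Put $c_z(x)=\zeta(x)(1-\zeta(x+z))$. Applying $L$ to the function $\zeta\mapsto\zeta(x)$ gives
$$
J(x)=\sum_zp(z)\big(c_z(x-z)-c_z(x)\big).
$$
For $t'\le t\le t'+n$, Dynkin's formula reads
$$
u_t-u_{t'}=\int_{t'}^tP_rJ_s\,ds+M_{t',t}.
$$
Here $M_{t',t}$ is a martingale increment, and by (\ref{int})
\begin{equation}\label{mart}
\|M_{t',t}\|^2\le n\sum_{x,z}p(z)(\nabla_z\pi_r(x))^2=2n\int\psi e^{-2r\psi}d\theta\le CK^{-3/2}n^{-2}.
\end{equation}
Also $\la v,P_rJ\ra=\sum_zp(z)\la\nabla_zP_rv,c_z\ra\le r^{-1/2}\|v\|$ by (\ref{op}). Thus $\|P_rJ\|\le K^{-1/2}/n$, and (\ref{slow}) follows.

Write $W=J+AF$. Then $Y_j=M_{t_j,t_{j+1}}+Z_j$, where
$$
Z_j=\int_{t_j}^{t_{j+1}}P_rW_t\,dt.
$$
By (\ref{mart}) the martingale terms contribute at most $CK^{-3/4}$ to the sum in (\ref{law}). By the Cauchy--Schwarz inequality it remains to prove
\begin{equation}\label{Z}
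\sum_{j=0}^{n-1}\|Z_j\|^2\le\frac C{Kn}.
\end{equation}

We first work on the torus and write $(\phi,\chi)=\sum_{x\in\Lambda}\phi(x)\chi(x)$. For $\phi:\Lambda\to\R$, regard $(\phi,W)$ as a function of the configuration. By Lemma~\ref{lemA} of the Appendix, the quadratic form of the operator $L+(\phi,W)$ is at most $C_0(\phi,-S\phi)|g|_2^2$. Differentiating the squared norm along its semigroup, we find that this semigroup has $\ell^2$ norm at most $\exp(C_0t(\phi,-S\phi))$ at time $t$.

Since $|\mu_0^N|_2\le1$ and $|1|_2=2^{|\Lambda|/2}$, the Feynman--Kac formula gives, for any deterministic $\phi_0,\ldots,\phi_{n-1}$,
\begin{equation}\label{FK}
\E\exp\Big(\sum_j\int_{t_j}^{t_{j+1}}(\phi_j,W_t)\,dt\Big)\le2^{|\Lambda|/2}\exp\Big(C_0n\sum_j(\phi_j,-S\phi_j)\Big).
\end{equation}
Take $\phi_j=\beta P_r\gamma_j$, where $\beta^2=r/(C_0n)$ and the $\gamma_j(x)$ are independent standard Gaussian variables, independent of the process. Averaging (\ref{FK}) over them yields
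$$
\E\exp\Big(\frac{\beta^2}2\sum_j(Z_j,Z_j)\Big)\le2^{|\Lambda|/2}\prod_\theta\big(1-2r\psi(\theta)e^{-2r\psi(\theta)}\big)^{-n/2},
$$
where $\theta$ runs over the dual group of $\Lambda$. The Gaussian integral converges because $2r\psi e^{-2r\psi}<1/2$.

Now apply Jensen's inequality, translation invariance, and the bound $-\log(1-y)\le2y$ for $0\le y\le1/2$. We obtain
$$
\frac{\beta^2}2\sum_j\E Z_j(0)^2\le\frac12+\frac{2nr}{|\Lambda|}\sum_\theta\psi(\theta)e^{-2r\psi(\theta)}.
$$
Let $N\to\infty$. The left side converges to the same expression for $\zeta$, since $P_rW(0)$ is a continuous function of the configuration. By (\ref{int}) the limit of the right side is at most $1/2+Cnr^{-1/2}\le C$. As $\beta^2=Kn/C_0$, this proves (\ref{Z}).
\end{proof}

We now identify the flux in (\ref{law}). For a function $h$ of time write $\Av h=T^{-1}\int_0^Th(t)\,dt$.

\begin{lemma}\label{lem3}
For fixed $K\ge1$ and $\ell\ge1$,
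\begin{gather}
\limsup_{n\to\infty}\Av\|P_\ell\zeta_t-P_r\zeta_t\|\le C\ell^{-1/4},\label{two}\\
\lim_{n\to\infty}\Av\|P_rF_t-f(P_r\zeta_t)\|=0.\label{one}
\end{gather}
\end{lemma}

\begin{proof}
Let $r\ge\ell$, fix $t$, and write $\zeta=\zeta_t$. The operator $B=(P_\ell-P_r)\int_\ell^rP_s\,ds$ is the convolution with an even summable kernel $b$. Its symbol is $\hat b=(e^{-\ell\psi}-e^{-r\psi})^2/\psi\ge0$, and $-SB=(P_\ell-P_r)^2$. With $\Phi=B\zeta$, identity (\ref{form}) gives
\begin{equation}\label{tb}
\|P_\ell\zeta-P_r\zeta\|^2=\frac12\sum_zp(z)\la\nabla_z\zeta,\nabla_z\Phi\ra.
\end{equation}

Put $b_z=b(0)-b(z)\ge0$. The quantity $\nabla_z\Phi(0)-b_z\nabla_z\zeta(0)$ depends on neither $\zeta(0)$ nor $\zeta(z)$. Therefore its product $g$ with $\nabla_z\zeta(0)$ satisfies $g\circ\sigma_{0,z}=-g$. Applying (\ref{kappa}) to $g$ and using $\kappa_z\le\sqrt2$, we get
$$
\la\nabla_z\zeta,\nabla_z\Phi\ra\le2b_z+\kappa_z(\mu_t)\|\nabla_z\Phi\|.
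$$
Furthermore,
$$
\sum_zp(z)b_z=\int\psi\hat b\,d\theta\le C\ell^{-1/2},\qquad \sum_zp(z)\|\nabla_z\Phi\|^2\le2\sup_\theta\psi\hat b^2\le2r.
$$
Hence (\ref{tb}) is at most $C\ell^{-1/2}+\sqrt r\,\delta(\mu_t)$. By Lemma~\ref{lem1}, $\int_0^T\delta(\mu_t)\,dt=o(\sqrt T)$, so $\sqrt r\,\Av\delta(\mu_t)\to0$. This proves (\ref{two}).

Next, let $h_\ell(\mu)$ be the norm $\|P_\ell F-f(P_\ell\zeta)\|$ computed under a translation invariant law $\mu$. It is continuous in $\mu$. If $\delta(\mu)=0$, then $\mu$ is invariant under all $\sigma_{x,x+z}$ with $p(z)>0$, and by (\ref{ND}) under all finite permutations. By de Finetti's theorem it is then a mixture of Bernoulli measures.

Under $\nu_\alpha$ the variables $P_\ell\zeta(0)$ and $P_\ell F(0)$ have means $\alpha$ and $f(\alpha)$, and variances at most $3\sum_x\pi_\ell(x)^2$. Thus $h_\ell(\mu)\le C\ell^{-1/4}$ when $\delta(\mu)=0$. By compactness and lower semicontinuity, there is $\delta_\ell>0$ such that $h_\ell(\mu)\le2C\ell^{-1/4}$ whenever $\delta(\mu)\le\delta_\ell$. By Lemma~\ref{lem1} the set of times with $\delta(\mu_t)>\delta_\ell$ has finite measure. Consequently
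\begin{equation}\label{ob}
\limsup_{n\to\infty}\Av h_\ell(\mu_t)\le2C\ell^{-1/4}.
\end{equation}

Finally put $u=P_r\zeta$ and $P=P_{r-\ell}$, so that $u=PP_\ell\zeta$. Since $f$ is $1$-Lipschitz on $[0,1]$,
$$
\|Pf(u)-f(u)\|^2\le\sum_z\pi_{r-\ell}(z)\|\nabla_zu\|^2=2\la u,u-Pu\ra\le2\|P_\ell\zeta-u\|.
$$
It follows that
$$
\|P_rF-f(u)\|\le h_\ell(\mu_t)+\|P_\ell\zeta-u\|+\big(2\|P_\ell\zeta-u\|\big)^{1/2}.
$$
Average in time, use (\ref{two}) and (\ref{ob}), and let $\ell\to\infty$. This gives (\ref{one}).
\end{proof}

\section{Coupled processes. Proof of Theorems~\ref{th1},~\ref{th2}}\label{sec3}

Let $\eta_t,\xi_t$ be as in Theorem~\ref{th2}. Suppose that (\ref{dec}) fails. By Proposition~\ref{pro1}, $D(t)$ decreases to a limit $2a>0$. The two processes have the same density, so
$$
\E(\eta_t(0)-\xi_t(0))_+=\E(\xi_t(0)-\eta_t(0))_+=D(t)/2\ge a.
$$
Fix
$$
M=8a^{-4},\qquad \varepsilon=\frac{a^2}{32M}.
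$$
Choose $t_*$ with $D(t_*)\le2a+2\varepsilon$. The pair $(\eta_{t_*},\xi_{t_*})$ is ergodic, because it is a factor of the product of the ergodic field $\eta_0$ with the i.i.d.\ field formed by $\xi_0$ and the clocks. We move the origin of time to $t_*$. From now on we use only that $(\eta_0,\xi_0)$ is ergodic and that $\xi_t$ has law $\nu_\alpha$.

\medskip
\emph{Step 1. Replacement by ordered processes.}
Let $\zeta^+_t,\zeta^-_t$ be the exclusion processes coupled with $\eta_t,\xi_t$ and started from $\eta_0\vee\xi_0$ and $\eta_0\wedge\xi_0$. Put
$$
w_t^+=\zeta_t^+-\xi_t,\qquad w_t^-=\xi_t-\zeta_t^-.
$$
The coupling preserves order, so these fields take values in $\{0,1\}$ and
$$
w_t^+\ge(\eta_t-\xi_t)_+,\qquad w_t^-\ge(\xi_t-\eta_t)_+.
$$
Both have the constant mean $a_0=D(0)/2\in[a,a+\varepsilon]$. Therefore, for all $t\ge0$,
\begin{equation}\label{close}
\E|w_t^+-(\eta_t-\xi_t)_+|(0)\le\varepsilon,\qquad \E|w_t^--(\xi_t-\eta_t)_+|(0)\le\varepsilon.
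\end{equation}

With the parameters (\ref{par}), define the fields
$$
U_t=P_rw_t^+,\qquad V_t=P_rw_t^-,
$$
which take values in $[0,1]$. Apply Lemma~\ref{lem2} to each of $\zeta^+,\xi,\zeta^-$ and subtract. We see that $U$ and $V$ satisfy (\ref{slow}), and that
\begin{equation}\label{UV}
\begin{aligned}
U_{t_{j+1}}-U_{t_j}&=-\int_{t_j}^{t_{j+1}}Aq_t^+dt+Y_j^+,\\
V_{t_{j+1}}-V_{t_j}&=-\int_{t_j}^{t_{j+1}}Aq_t^-dt+Y_j^-,
\end{aligned}
\end{equation}
where $\|q^\pm_t\|\le1$ and $\sum_j\|Y_j^\pm\|\le CK^{-1/2}$.

By (\ref{one}), the fluxes $q^+$ and $q^-$ are asymptotically equal to $f(P_r\xi+U)-f(P_r\xi)$ and $f(P_r\xi)-f(P_r\xi-V)$. By (\ref{int}), $\|P_r\xi_t-\alpha\|\le Cr^{-1/4}$. Hence, with $c=1-2\alpha$ and for fixed $K$,
\begin{equation}\label{flux}
q^+=cU-U^2+\omega^+,\qquad q^-=cV+V^2+\omega^-,\qquad \lim_{n\to\infty}\Av\|\omega_t^\pm\|=0.
\end{equation}

\medskip
\emph{Step 2. The fields $U$ and $V$ hardly overlap.}
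We claim that, for fixed $K$,
\begin{equation}\label{overlap}
\limsup_{n\to\infty}\Av\la U_t,V_t\ra\le2\varepsilon.
\end{equation}
Fix $\ell\ge1$. The operator $Q=e^{2\ell(S+A)}$ has the form $\sum_zQ(z)\tau_z$, where $Q(\cdot)$ is the law at time $2\ell$ of the walk with jump law $p$. Relation (\ref{opp}) holds for every $z$ with $Q(z)>0$. Together with (\ref{close}) this gives
$$
\limsup_{t\to+\infty}\la w_t^+,Qw_t^-\ra\le2\varepsilon.
$$
On the other hand, $\la w^+,Qw^-\ra=\la P_\ell w^+,e^{2\ell A}P_\ell w^-\ra$, and $e^{2\ell A}$ is an isometry. Therefore
$$
|\la w^+,Qw^-\ra-\la U,V\ra|\le\|P_\ell w^+-U\|+\|P_\ell w^--V\|+2\ell\|AP_r\|.
$$
By (\ref{two}), applied to $\zeta^+,\xi,\zeta^-$, and by (\ref{op}), the upper limit in (\ref{overlap}) is at most $2\varepsilon+C\ell^{-1/4}$. Letting $\ell\to\infty$ proves the claim.

\medskip
\emph{Step 3. The interaction functional.}
Set $\lambda=M/T$ and
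$$
G=\lambda(\lambda-S+A)^{-1}=\lambda\int_0^\infty e^{-\lambda s}e^{s(S-A)}ds.
$$
Then $G=\sum_zG(z)\tau_z$ with a probability kernel $G(\cdot)$, and its symbol is $\lambda/(\lambda+\psi+im)$. In particular,
\begin{equation}\label{res}
AG=\lambda-\lambda G+SG,\qquad \|AG\|\le\lambda.
\end{equation}
Define
$$
I(t)=\la U_t,GV_t\ra\in[0,1].
$$
If $\varsigma$ is the cross-spectral measure of $w_0^+$ and $w_0^-$, then
$$
I(0)=\int_{\T^d}e^{-2r\psi}\frac\lambda{\lambda+\psi+im}\,d\varsigma.
$$
The integrand is bounded by $1$. By (\ref{ND}) it tends to the indicator of $\{0\}$ as $n\to\infty$. By the ergodic theorem, $\varsigma(\{0\})$ is the product of the two means. Thus
\begin{equation}\label{start}
\lim_{n\to\infty}I(0)=a_0^2\ge a^2.
\end{equation}

We now estimate the growth of $I$. From (\ref{UV}) and the antisymmetry of $A$,
\begin{multline*}
I(t_{j+1})-I(t_j)=\int_{t_j}^{t_{j+1}}\big(\la q_t^+,AGV_{t_{j+1}}\ra-\la U_{t_j},AGq_t^-\ra\big)dt\\
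+\la Y_j^+,GV_{t_{j+1}}\ra+\la U_{t_j},GY_j^-\ra.
\end{multline*}
The last two terms are bounded in absolute value by $\|Y_j^+\|+\|Y_j^-\|$. By (\ref{slow}) and (\ref{res}), replacing $V_{t_{j+1}},U_{t_j}$ by $V_t,U_t$ changes the integrand by at most $C\lambda K^{-1/2}$.

After this replacement we insert (\ref{flux}). The terms containing $c$ cancel, and those containing $\omega^\pm$ are bounded by $\lambda\|\omega^\pm\|$. By (\ref{res}), what remains is
\begin{align*}
-\la U^2,AGV\ra-\la U,AG(V^2)\ra={}&\lambda\big(\la U^2,GV\ra+\la U,G(V^2)\ra\big)\\
&-\lambda\big(\la U^2,V\ra+\la U,V^2\ra\big)\\
&-\la U^2,SGV\ra-\la SG^*U,V^2\ra.
\end{align*}
The first line on the right is at least $\lambda I^2$, since $0\le U,V\le1$ and, by Jensen's inequality,
$$
\la U^2,GV\ra\ge\sum_zG(z)\,\E\big(U(0)V(z)\big)^2\ge I^2.
$$
The second line is at least $-2\lambda\la U,V\ra$. The third is at least $-2/r$, by (\ref{op}) and because $U$ and $V$ are images under $P_r$ of fields of norm at most $1$. Also, $I(t)^2\ge I(t_j)^2-CK^{-1/2}$ on $[t_j,t_{j+1}]$ by (\ref{slow}).

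Sum these estimates, using $\lambda n=M/n$, $\lambda T=M$ and $T/r=1/K$. For $0\le j\le n$ we obtain
\begin{equation}\label{growth}
I(t_j)\ge I(0)-\mathcal R+\frac Mn\sum_{i<j}I(t_i)^2,
\end{equation}
where
$$
\mathcal R=C(1+M)K^{-1/2}+M\Av\big(2\la U_t,V_t\ra+\|\omega_t^+\|+\|\omega_t^-\|\big).
$$

\medskip
\emph{Step 4. The contradiction.}
The constant $C$ depends only on $p$. Fix $K$ so large that $C(1+M)K^{-1/2}\le a^2/8$. By (\ref{flux}) and (\ref{overlap}),
$$
\limsup_{n\to\infty}\mathcal R\le a^2/8+4M\varepsilon=a^2/4.
$$
By (\ref{start}), $I(0)-\mathcal R\ge a^2/2$ for large $n$. Then (\ref{growth}) gives $I(t_j)\ge a^2/2$ for every $j$. Using (\ref{growth}) once more, with $j=n$, we get $I(T)\ge Ma^4/4=2$. This contradicts $I\le1$ and proves (\ref{dec}).

\medskip
Now suppose that (\ref{ND}) fails. Then there is $\theta\ne0$ in $\T^d$ with $\theta\cdot z\in2\pi\Z$ whenever $p(z)>0$. Let $\vartheta$ have the Haar distribution on the closure of the subgroup $\{\theta\cdot x:\ x\in\Z^d\}$ of $\R/2\pi\Z$. Put $\eta(x)=1$ if $\vartheta+\theta\cdot x\in[0,\pi)$ modulo $2\pi$, and $\eta(x)=0$ otherwise. The law of $\eta$ is ergodic, and its density lies strictly between $0$ and $1$. We have $\eta(x+z)=\eta(x)$ whenever $p(z)>0$. Hence no particle ever moves, and the law is not a Bernoulli measure. This finishes the proof of Theorem~\ref{th2}.

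\medskip
We turn to Theorem~\ref{th1}. Let $\mu$ be ergodic of density $\alpha$, and let $g$ depend on $k$ sites. Then
$$
|\E g(\eta_t)-\E_{\nu_\alpha}g|\le2k\|g\|_\infty D(t)\to0.
$$
For general $\mu$, the asserted limit follows from the ergodic decomposition and dominated convergence. The density of a configuration equals $\beta$ almost surely under $\nu_\beta$. So the limit is $\nu_\alpha$ exactly when $\rho=\alpha$ holds $\mu$-almost surely. Theorem~\ref{th1} is proved.

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $\mathcal M$ be the set of weak limit points, as $R\to\infty$, of the uniform distributions on the translates $\tau_x\eta_0$, $x\in C_R$. It is compact and consists of translation invariant laws. For $\mu\in\mathcal M$,
$$
\E_\mu|\eta^{(l)}(0)-\alpha|\le N_1(\eta_0^{(l)}-\alpha)\to0.
$$
Hence almost every ergodic component of $\mu$ has density $\alpha$.

Let $D_\mu(t)$ be the function $D(t)$ for independent initial configurations with laws $\mu$ and $\nu_\alpha$. It is the $\mu$-integral of a continuous function of the first configuration, so it is continuous in $\mu$. By Proposition~\ref{pro1} and Theorem~\ref{th2} it decreases to $0$ for each $\mu\in\mathcal M$. Dini's theorem now gives
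$$
N_1\big(\E|\eta_t-\xi_t|\big)=\max_{\mu\in\mathcal M}D_\mu(t)\to0.
$$

A Besicovitch almost periodic function is an $N_1$-limit of trigonometric polynomials. The local averages of a trigonometric polynomial converge uniformly to its mean, and $N_1(v^{(l)})\le N_1(v)$. So every Besicovitch almost periodic $\eta_0$ satisfies the hypothesis. Finally, if $\eta_0$ is periodic, then $\E|\eta_t(x)-\xi_t(x)|$ has the same periods in $x$. It therefore tends to $0$ at every site, which gives the weak convergence.
\end{proof}

\section{Appendix: A technical lemma}

We keep the notation of Section~\ref{sec2} on the torus $\Lambda$, with $N$ so large that $e\ne0$ in $\Lambda$. Recall that $W=J+AF$.

\begin{lemma}\label{lemA}
There is $C_0>0$, depending only on $p(e)$, such that for all $\phi:\Lambda\to\R$ and $g:\{0,1\}^\Lambda\to\R$
$$
\sum_\zeta(\phi,W(\zeta))\,g(\zeta)^2\le\EE(g)+C_0(\phi,-S\phi)\,|g|_2^2.
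$$
\end{lemma}

\begin{proof}
Summation by parts gives
$$
(\phi,W)=\sum_{x\in\Lambda}\sum_zp(z)\nabla_z\phi(x)\,\chi_{x,x+z},
$$
where
$$
\chi_{x,y}=\zeta(x)(1-\zeta(y))-\tfrac12\big(F(x)+F(y)\big).
$$
Terms with $x+z=x$ in $\Lambda$ vanish, so let $y\ne x$. Put $h_{x,y}=\frac12(\zeta(x)-\zeta(y))^2$, so that $F(x)=h_{x,x+e}$. Then
\begin{equation}\label{split}
2\chi_{x,y}=(\zeta(x)-\zeta(y))+(h_{x,y}-h_{x,x+e})+(h_{x,y}-h_{y,y+e}).
\end{equation}
Each of the three brackets has the form $h-h\circ\sigma$ with $0\le h\le1$. The exchange $\sigma$ is $\sigma_{x,y}$, $\sigma_{y,x+e}$ and $\sigma_{x,y+e}$, respectively, with the convention that $\sigma_{y,y}$ is the identity. For such a difference,
\begin{equation}\label{ibp}
\Big|\sum_\zeta(h-h\circ\sigma)g^2\Big|=\Big|\sum_\zeta h\,(g^2-g^2\circ\sigma)\Big|\le2|g|_2\,|g\circ\sigma-g|_2.
\end{equation}

Write $k(x,y)=|g\circ\sigma_{x,y}-g|_2$. If $y\ne x+e$, then $\sigma_{y,x+e}=\sigma_{x,x+e}\,\sigma_{x,y}\,\sigma_{x,x+e}$. Exchanges preserve the counting measure, so in all cases
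$$
k(y,x+e)\le k(x,y)+2k(x,x+e).
$$
In the same way $k(x,y+e)\le k(x,y)+2k(y,y+e)$. From (\ref{split}) and (\ref{ibp}) we get
$$
\Big|\sum_\zeta\chi_{x,y}\,g^2\Big|\le|g|_2\big(3k(x,y)+2k(x,x+e)+2k(y,y+e)\big).
$$
By (\ref{dir}),
$$
\sum_{x,z}p(z)k(x,x+z)^2=4\EE(g),\qquad \sum_xk(x,x+e)^2\le\frac{4\EE(g)}{p(e)}.
$$
Also $\sum_{x,z}p(z)(\nabla_z\phi(x))^2=2(\phi,-S\phi)$ and $\sum_zp(z)=1$. The Cauchy--Schwarz inequality therefore yields
$$
\sum_\zeta(\phi,W)\,g^2\le\big(6+8p(e)^{-1/2}\big)\big(2(\phi,-S\phi)\big)^{1/2}|g|_2\,\EE(g)^{1/2}.
$$
The lemma follows, with $C_0=\frac12(6+8p(e)^{-1/2})^2$.
\end{proof}

\end{document}
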